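\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{thm}[theor]{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\Omega}
\newcommand{\s}{\mathbf{s}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\gam}{\boldsymbol{\gamma}}
\newcommand{\de}{\partial}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Lev}{\operatorname{Lev}}
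\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Bergman--Einstein Hartogs Domains and Yau's Question]{Bergman--Einstein Hartogs Domains over Bounded Homogeneous Domains and a Negative Answer to Yau's Question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32A25, 32Q20; Secondary 32M10, 32M05, 53C55}
\keywords{Bergman metric, K\"ahler--Einstein metric, extremal metric, Hartogs domain, homogeneous Siegel domain}

\begin{document}

\begin{abstract}
Let $\W$ be a bounded homogeneous domain of rank $r$, realized as a Siegel domain, and let
$\delta^{\s}$ be its generalized power functions. We determine all the Hartogs domains
\[
\W_{m,\s}=\{(Z,\zeta)\in\W\times\C^m:\ \|\zeta\|^2<\delta^{\s}(Z)\},\qquad m\ge1,\quad \s\in[0,\infty)^r,
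\]
whose Bergman metric is K\"ahler--Einstein, or merely extremal, and we decide which of them are
homogeneous. Mossa's rigidity theorem is the case in which $\delta^{\s}$ is a negative power of
the Bergman kernel of $\W$.

The list contains non-homogeneous domains. Consequently, in every dimension $N\ge4$ there is a
bounded pseudoconvex domain which is not homogeneous and whose Bergman metric is complete and
K\"ahler--Einstein. This answers a question of Yau in the negative.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A bounded pseudoconvex domain carries two distinguished invariant K\"ahler metrics, the Bergman
metric and the complete K\"ahler--Einstein metric with $\Ric(g)=-g$. On a homogeneous domain they
agree. Yau \cite[p.~679]{Yau82} asked whether they can agree anywhere else.

\smallskip
\noindent\textbf{Question.}
Is every bounded domain with a complete K\"ahler--Einstein Bergman metric homogeneous?
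\smallskip

The known results are affirmative. For smoothly bounded strictly pseudoconvex domains the
statement is Cheng's conjecture, proved by Fu--Wong \cite{FW97} and Nemirovski--Shafikov
\cite{NS06} in dimension two and by Huang--Xiao \cite{HX21} in higher dimensions. It has since been
established for smoothly bounded pseudoconvex domains of finite type in $\C^2$ by Savale--Xiao
\cite{SX25}, for bounded pseudoconvex domains with real analytic boundary by Hsiao--Huang--Li
\cite{HHL26}, and for smooth Reinhardt domains by Yuan \cite{Yua26}.

Among domains with singular boundary, much of the evidence comes from Hartogs domains.
Ebenfelt--Xiao--Xu \cite[Proposition~1.10]{EXX24} treated egg domains, and Loi--Mossa--Zuddas
\cite{LMZ25} treated Cartan--Hartogs domains. Mossa \cite[Theorem~A]{Mos26} then considered
\begin{equation}\label{mossa}
\{(Z,\zeta)\in\W\times\C^m:\ \|\zeta\|^2<K_\W(Z)^{-s}\},\qquad s>0,
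\end{equation}
where $\W\subset\C^n$ is any bounded homogeneous domain and $K_\W$ is its Bergman kernel on the
diagonal. He showed that the Bergman metric of \eqref{mossa} is Einstein only if $\W\cong\B^n$ and
$s=1/(n+1)$, in which case \eqref{mossa} is a ball. More recently, Hao--Chen--Wang--Zhang
\cite{HCWZ26} characterized the ball in the same way among the Hartogs domains
$\{\|\zeta\|^2<e^{-\varphi}\}$ with $m\ge2$ over a simply connected bounded pseudoconvex base, when
$\varphi$ is the potential of a complete K\"ahler metric. In all of these results the weight
$\varphi$ is strictly plurisubharmonic.

In this paper we keep the base homogeneous and allow all the plurisubharmonic weights compatible
with its homogeneity, including the degenerate ones. We classify the Einstein cases, and we find
among them a negative answer to the Question.

Realize $\W$ as a homogeneous Siegel domain of rank $r$. This realization comes with nonnegative
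integers $p_k,q_k,b_k$ and positive functions $\delta_k$, for $1\le k\le r$, which are recalled in
Section~\ref{sec:prel}. For example, on the space of symmetric $r\times r$ matrices $Z$ with
$\im Z>0$ one has $p_k=k-1$, $q_k=r-k$, $b_k=0$, and $\delta_1\cdots\delta_k$ is the $k$-th leading
principal minor of $\im Z$. Put $\delta^{\s}=\delta_1^{s_1}\cdots\delta_r^{s_r}$ and
\[
\W_{m,\s}:=\{(Z,\zeta)\in\W\times\C^m:\ \|\zeta\|^2<\delta^{\s}(Z)\},\qquad m\ge1,\quad\s\in[0,\infty)^r.
\]
The condition $s_k\ge0$ for all $k$ is exactly pseudoconvexity (Lemma~\ref{levi}). Each $\W_{m,\s}$ is
biholomorphic to a bounded domain and has a complete Bergman metric (Lemma~\ref{bounded}). Up to
biholomorphism, the domains \eqref{mossa} form the single ray $\s=s\gam$, where
$\gamma_k=2+p_k+q_k+b_k$. We write $\e_1,\dots,\e_r$ for the standard basis of $\R^r$.

\begin{thmx}\label{main}
Let $\W$ be a homogeneous Siegel domain of rank $r$, let $m\ge1$ and let $\s\in[0,\infty)^r$. For the
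Bergman metric $g$ of $\W_{m,\s}$ the following are equivalent:
\begin{enumerate}[\rm(1)]
\item $g$ is K\"ahler--Einstein;
\item $g$ has constant scalar curvature;
\item $g$ is extremal in the sense of Calabi;
\item either $\s=0$, or there is an index $k$ such that one of the following holds:
\begin{enumerate}[\rm(a)]
\item $q_k=0$ and $\s=\e_k$;
\item $q_k>0$, $p_k=b_k=0$ and $\s=\bigl(1+\frac{q_k}{2}\bigr)\e_k$.
\end{enumerate}
\end{enumerate}
Moreover, $\W_{m,\s}$ is homogeneous if and only if $\s=0$ or {\rm(a)} holds. In case {\rm(b)}, the
orbits of $\Aut(\W_{m,\s})$ are the level sets of $\|\zeta\|^2/\delta^{\s}(Z)$.
\end{thmx}

Case (a) gives homogeneous Siegel domains, such as the ball and Pyatetskii-Shapiro's
four-dimensional non-symmetric domain. Case (b) is the new phenomenon. Its simplest instances can
be written down and checked by hand.

\begin{thmx}\label{counter}
Let $q,m\ge1$ and $\sigma=1+\frac q2$. Let $D_{q,m}$ be the set of points
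$(z_1,w,z_2,\zeta)\in\C\times\C^q\times\C\times\C^m$ such that $\im z_1>0$ and
\[
\rho_1:=(\im z_1)^{\sigma}-\|\zeta\|^2>0,\qquad
\rho_2:=\im z_2-\frac{\|\im w\|^2}{\im z_1}>0.
\]
Then $D_{q,m}$ is biholomorphic to a bounded, contractible, hyperconvex domain, and its Bergman
kernel is
\begin{equation}\label{kex}
K=\frac{(q+2)!\,(m+1)!}{2^{q+5}\,\pi^{q+m+2}}\;\frac{1}{\rho_1^{\,m+2}\,\rho_2^{\,q+2}}.
\end{equation}
Its Bergman metric is complete and satisfies $\Ric(g)=-g$, but $D_{q,m}$ is not homogeneous.
For each $N\ge4$, the $N-3$ domains $D_{q,m}$ with $q+m+2=N$ are pairwise non-biholomorphic.
\end{thmx}

The example of lowest dimension is the unbounded convex domain
\[
D_{1,1}=\Bigl\{(Z,\zeta)\in\operatorname{Sym}_2(\C)\times\C:\ \im Z>0,\ |\zeta|^2<(\im Z_{11})^{3/2}\Bigr\}\subset\C^4.
\]
To our knowledge these are the first counterexamples to Yau's question. They do not decide it in
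dimensions two and three, nor for domains with smooth boundary.

\begin{remark}
The family $\W_{m,\s}$ has an intrinsic description, which is not needed in the proofs. Suppose that
$\varphi$ is smooth and plurisubharmonic on a bounded homogeneous domain, and that
$i\de\bar\de\varphi$ is invariant under a transitive group of automorphisms. Adding this form to the
Bergman form gives a homogeneous K\"ahler metric. By Dorfmeister's description of such metrics
\cite{Dor85} (see also \cite{DIL12}), in a suitable Siegel realization $\varphi+\log\delta^{\s}$ is
pluriharmonic for some $\s$. Hence $\{\|\zeta\|^2<e^{-\varphi}\}$ is biholomorphic to $\W_{m,\s}$.
\end{remark}

For bounded pseudoconvex domains with a smooth strongly pseudoconvex boundary point, the
equivalence of (1), (2) and (3) is due to Ebenfelt--Ganguly \cite{EG26}. In dimension at least three,
(2)$\Rightarrow$(1) was obtained independently by Li--Liu \cite{LL26}. The hypersurface
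$\|\zeta\|^2=\delta^{\s}$ is Levi degenerate as soon as some $s_k$ vanishes, so we give a direct
argument.

The proof of Theorem~\ref{main} starts from Gindikin's formula for weighted Bergman kernels
\cite{Gin64}. Summing it over the fiber, as in Ishi--Park--Yamamori \cite{IPY17} and Ishi \cite{Ish},
gives a kernel of the form of Calabi's ansatz \cite{Cal79}, with a rational radial factor. The pole
count which forces this factor to be a pure power is taken from \cite{LMZ25,Mos26}, and the
subsequent comparison of roots adapts the one in \cite{Mos26}. In our setting that comparison leads to
the equation $(d-1)q_k=0$, where $d$ is the rank of the Levi form of the weight. For a strictly
plurisubharmonic weight, $d=1$ means that the base is a disc. For a degenerate weight, $d=1$ is
compatible with $q_k>0$, and this is case (b). To prove non-homogeneity, we show that a
one-parameter group of automorphisms moving the zero section would produce a holomorphic vector
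field tangent to a line field which is not holomorphic.

\begin{cor}
Let $\W$ be a homogeneous Siegel domain of dimension $n$, and let $m\ge1$.
\begin{enumerate}[\rm(i)]
\item If all $s_k$ are positive, the Bergman metric of $\W_{m,\s}$ is extremal if and only if $r=1$
and $s_1=1$, and then $\W_{m,\s}\cong\B^{n+m}$. For $\s=s\gam$ this contains
\cite[Theorem~A]{Mos26}.
\item If $\W$ is a tube domain other than a product of half-planes, some $\W_{m,\s}$ is
non-homogeneous and has a complete K\"ahler--Einstein Bergman metric.
\item If $n+m\le3$, every $\W_{m,\s}$ with K\"ahler--Einstein Bergman metric is homogeneous.
\end{enumerate}
\end{cor}

\begin{proof}
(i) For such $\s$, condition (4) forces $r=1$, hence $q_1=0$, and so $s_1=1$. Then $\W_{m,\s}$ is
$\{\im z>\|u\|^2+\|\zeta\|^2\}$, which is biholomorphic to the ball. Note that $\gamma_1=n+1$ when $r=1$.

(ii) All $b_k$ vanish and some $q_k$ is positive. By \eqref{pqb}, the least such $k$ has $p_k=0$, so
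case (b) occurs.

(iii) If some $q_k$ is positive, then $r\ge2$ and $n\ge r+1\ge3$. Thus case (b) requires $n+m\ge4$.
\end{proof}

Section~\ref{sec:A} contains the proof of Theorem~\ref{main}. In Section~\ref{sec:B} we prove
Theorem~\ref{counter}, recomputing the kernel and the metric of $D_{q,m}$ by elementary means.

\section{Proof of Theorem~\ref{main}}\label{sec:A}

\subsection{Preliminaries}\label{sec:prel}

We write $\Lev f=\sum f_{\alpha\bar\beta}\,dz_\alpha\,d\bar z_\beta$ for the Levi form of $f$. Thus the
Bergman metric of a domain with kernel $K$ is $g=\Lev\log K$, and $\Ric(g)=-\Lev\log\det g$. The scalar
curvature $\Scal$ and the Laplacian $\Delta f$ are the $g$-traces of $\Ric(g)$ and $\Lev f$. The metric
is extremal if $\nabla^{1,0}\Scal$ is a holomorphic vector field. We put
$(a)_j=a(a+1)\cdots(a+j-1)$ and $(a)_0=1$.

We recall the structure theory of bounded homogeneous domains; see \cite[Chapter~2]{PS69},
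\cite{Gin64} and \cite[Section~2]{IPY17}. Every such domain is biholomorphic to a Siegel domain
\[
\W=\{Z=(z,u)\in V_\C\times U:\ Y(Z):=\im z-Q(u,u)\in C\}
\]
of the following kind, and conversely. Here $C$ is an open convex cone containing no line in a real
vector space $V$, the space $U$ is complex, and $Q\colon U\times U\to V_\C$ is a $C$-positive Hermitian
map. A connected split solvable group $H=\exp\mathfrak n\rtimes A$ acts linearly on $V$ and $U$,
satisfies $Q(hu,hu')=hQ(u,u')$, and is simply transitive on $C$. One has
$A=\{a(\tau):\tau\in(0,\infty)^r\}$, and there are decompositions
\[
V=\bigoplus_k\R E_k\oplus\bigoplus_{k<l}V_{lk},\qquad U=\bigoplus_kU_k,\qquad
\mathfrak n=\bigoplus_{k<l}\mathfrak n_{lk},
\]
such that $a(\tau)$ acts on $\R E_k$, $V_{lk}$, $U_k$, $\mathfrak n_{lk}$ with the weights
$\tau_k^2$, $\tau_k\tau_l$, $\tau_k$, $\tau_l/\tau_k$, respectively. The point $E=\sum E_k$ lies in $C$, and
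$T\mapsto TE=TE_k$ is an isomorphism $\mathfrak n_{lk}\to V_{lk}$. Set
\begin{equation}\label{pqb}
p_k=\sum_{i<k}\dim V_{ki},\qquad q_k=\sum_{l>k}\dim V_{lk},\qquad b_k=\dim_\C U_k,
\end{equation}
and
\[
n_k=1+p_k+b_k,\qquad \gamma_k=n_k+1+q_k.
\]
Then $\sum n_k=n=\dim_\C\W$.

Let $\chi_k$ be the character of $H$ which is trivial on $\exp\mathfrak n$ and has
$\chi_k(a(\tau))=\tau_k^2$. Define $\delta_k$ on $C$ by $\delta_k(hE)=\chi_k(h)$, and on $\W$ by
$\delta_k(Z)=\delta_k(Y(Z))$. The affine maps
\begin{equation}\label{group}
(z,u)\longmapsto\bigl(hz+z_0+2iQ(hu,u_0)+iQ(u_0,u_0),\ hu+u_0\bigr),
\end{equation}
with $h\in H$, $z_0\in V$, $u_0\in U$, form a connected group $G$ which is transitive on $\W$. The map
\eqref{group} multiplies $\delta_k$ by $\chi_k(h)$. We use the base point $o=(iE,0)$, where every
$\delta_k$ equals $1$.

The analytic input is Gindikin's formula \cite{Gin64}; see also \cite[Section~2]{IPY17} and
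\cite{CP21}. The functions $\delta^{\s}$ extend holomorphically and without zeros to $C+iV$. For
$\s\in[0,\infty)^r$, the reproducing kernel of $A^2(\W,\delta^{\s}dV)$ is
\begin{equation}\label{gind}
K_{\s}(Z,Z')=c_\W\,F(\s)\,\delta^{-\s-\gam}\Bigl(\frac{z-\bar z'}{2i}-Q(u,u')\Bigr),
\end{equation}
where $c_\W>0$ does not depend on $\s$ and
\[
F(\s)=\prod_{k=1}^r\frac{(s_k+1+\frac{q_k}2)_{n_k}}{(1+\frac{q_k}2)_{n_k}}
=\prod_{k=1}^r\prod_{i=1}^{n_k}\Bigl(1+\frac{s_k}{i+\frac{q_k}{2}}\Bigr).
\]
In particular $K_\W=c_\W\delta^{-\gam}$. The restriction of $F$ to the line $\R\gam$ is the polynomial
$F_\W$ of \cite{Mos26}.

Put $\varphi_k=-\log\delta_k$. The forms $\Lev\varphi_k$ are $G$-invariant, and we denote by $L_k$ their
values at $o$. The tangent space at $o$ is the direct sum of the subspaces
\[
W_k=\C E_k\oplus\bigoplus_{i<k}(V_{ki})_\C\oplus U_k,\qquad \dim_\C W_k=n_k.
\]

\begin{lem}\label{levi}
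The form $L_k$ is positive definite on $W_k$, and its kernel is $\bigoplus_{j\ne k}W_j$. In particular,
for $\s\in\R^r$ the function $-\log\delta^{\s}$ is plurisubharmonic if and only if all $s_k\ge0$.
\end{lem}

\begin{proof}
Let $f=-\log\delta_k$ on $C$, and let $E_k^*$ be the coordinate along $E_k$. For $T$ in the Lie algebra
of $H$ and $y\in C$ we have $df_y(Ty)=-d\chi_k(T)$. Let $A_j$ be the generators of $A$ with
$d\chi_i(A_j)=1$ for $i=j$ and $0$ otherwise, so that $A_jE=E_j$. Taking $y=E$ gives $df_E=-E_k^*$.
Differentiating with respect to $y$ at $E$ gives
\[
\Hess f_E(v,TE)=E_k^*(Tv),\qquad v\in V.
\]
The right-hand side vanishes for $T=A_j$ with $j\ne k$. It also vanishes for $T\in\mathfrak n_{li}$
with $l\ne k$, because $\tau_k^2\tau_i/\tau_l$ is then not a weight of $V$. Hence the kernel of
$\Hess f_E$ contains $E_j$ for $j\ne k$ and $V_{li}$ for $l\ne k$. Now
\[
L_k(v,u)=\tfrac14\Hess f_E(v,\bar v)+E_k^*\bigl(Q(u,u)\bigr),\qquad (v,u)\in V_\C\times U.
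\]
Since $Q(U_i,U_j)$ has weight $\tau_i\tau_j$, it is annihilated by $E_k^*$ unless $i=j=k$. So the kernel
of $L_k$ contains $W_j$ for every $j\ne k$. Finally, $\sum_j\gamma_jL_j$ is the Bergman metric of $\W$ at
$o$. It is positive definite, and it restricts to $\gamma_kL_k$ on $W_k$.
\end{proof}

From now on we fix $m\ge1$ and $\s\in[0,\infty)^r$, and we write
\[
D=\W_{m,\s},\qquad \varphi=\sum_ks_k\varphi_k,\qquad t=e^{\varphi}\|\zeta\|^2,\qquad
\Sigma=\W\times\{0\},\qquad d=\sum_{s_k>0}n_k.
\]
The map \eqref{group} lifts to an automorphism of $D$ which multiplies $\zeta$ by
$\prod_k\chi_k(h)^{s_k/2}$. With the unitary group of the fiber, we obtain an action of $G\times U(m)$
on $D$ whose orbits are the level sets of $t$.

\begin{lem}\label{bounded}
The domain $D$ is contractible and biholomorphic to a bounded hyperconvex domain. Its Bergman
metric is complete.
\end{lem}

\begin{proof}
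The domain retracts onto the convex set $\Sigma$. Let $f(Z)=\delta^{-\s}((z+iE)/2i)$, a holomorphic
function without zeros on $\W$. By \eqref{gind}, the inequality
$|K_{j\s}(Z,o)|^2\le K_{j\s}(Z,Z)K_{j\s}(o,o)$ reads
\[
\bigl|\delta^{-\gam}((z+iE)/2i)\bigr|^2\,|f(Z)|^{2j}\le\delta^{-\gam}(Z)\,\delta^{-j\s}(Z).
\]
Taking $j$-th roots and letting $j\to\infty$, we get $|f|^2\delta^{\s}\le1$. Hence, if $\Phi$ is a bounded
realization of $\W$, the map $(Z,\zeta)\mapsto(\Phi(Z),f(Z)\zeta)$ is a bounded realization of $D$.

For the rest we follow \cite[Corollary~1.2]{Mos26}. By \cite[p.~161]{KO07}, $\W$ has a continuous
negative plurisubharmonic exhaustion $\psi$. By Lemma~\ref{levi}, $\log t$ and hence $t$ are
plurisubharmonic, so $\max\{\psi,t-1\}$ is such an exhaustion of $D$. Bounded hyperconvex domains are
Bergman complete \cite{BP98}.
\end{proof}

We next compute the kernel $K$ of $D$ on the diagonal. The monomials $\zeta^\alpha$ are orthogonal on
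each fiber, with squared norms $\pi^m\alpha!\,\delta^{(|\alpha|+m)\s}/(|\alpha|+m)!$. Expanding in powers of
$\zeta$ gives the Forelli--Rudin formula \cite{Lig89}
\begin{equation}\label{FR}
K(Z,\zeta)=\frac1{\pi^m}\sum_{j\ge0}(j+1)_m\,K_{(j+m)\s}(Z,Z)\,\|\zeta\|^{2j}.
\end{equation}
Introduce the polynomials
\begin{equation}\label{PM}
P(\xi)=F(\xi\s),\qquad M(\xi)=\prod_{k=1}^r\Bigl(1+\frac{s_k}{\gamma_k}\,\xi\Bigr)^{n_k}.
\end{equation}
Both have degree $d$ and take the value $1$ at $0$. By \eqref{gind} and \eqref{FR},
\begin{equation}\label{kR}
K=\pi^{-m}K_\W\,e^{m\varphi}R(t),\qquad R(t)=\sum_{j\ge0}(j+1)_m\,P(j+m)\,t^j.
\end{equation}
Write $P(\xi)=\sum_{i=0}^dc_i(\xi+1)_i$, so that $c_d\ne0$. Since $(j+1)_m(j+m+1)_i=(j+1)_{m+i}$ and
$\sum_j(j+1)_\nu t^j=\nu!\,(1-t)^{-\nu-1}$, we obtain
\begin{equation}\label{Rrat}
R(t)=\sum_{i=0}^d\frac{c_i\,(m+i)!}{(1-t)^{m+i+1}}=\frac{R_0(t)}{(1-t)^{\ell}},\qquad \ell:=d+m+1.
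\end{equation}
Here $R_0$ is a polynomial with $R_0(0)>0$ and $R_0(1)\ne0$.

\subsection{The determinant formula and the Laplacian}

Set
\[
p(t)=\frac{R'(t)}{R(t)},\qquad x(t)=t\,p(t),\qquad J=\frac{\det g}{K}.
\]
The Taylor coefficients of $R$ are positive, so $p>0$ on $[0,1)$. The function $J$ is invariant under
$\Aut(D)$, and hence depends only on $t$. By its definition,
\begin{equation}\label{ric}
\Ric(g)=-g-\Lev\log J,\qquad \Scal=-(n+m)-\Delta\log J.
\end{equation}

\begin{lem}\label{det}
One has $x'>0$ on $[0,1)$, and there is a constant $C_0>0$ such that
\begin{equation}\label{J}
J=C_0\,\frac{M(m+x)\,p^{m-1}\,x'}{R}.
\end{equation}
Let $\mu(\xi)=\xi^{m-1}M(m+\xi)$. For every smooth function $f$ of $t$ and for $0<t<1$,
\begin{equation}\label{lap}
\Delta f=\frac{\mu'(x)}{\mu(x)}\,tf'+\frac{(tf')'}{x'}=\frac{1}{\mu(x)\,x'}\,\frac{d}{dt}\bigl(\mu(x)\,tf'\bigr).
\end{equation}
\end{lem}

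\begin{proof}
By invariance it suffices to work at a point $(o,\zeta)$, where $t=\|\zeta\|^2$. Let
$\vartheta=d\zeta+\zeta\,\de\varphi$. The coframe $(dZ,\vartheta)$ is obtained from $(dZ,d\zeta)$ by a matrix
of determinant one. At our point, $\de t=\langle\vartheta,\zeta\rangle$ and
$\Lev t=t\Lev\varphi+\|\vartheta\|^2$. Therefore
\[
\Lev f=tf'\sum_ks_kL_k+f'\|\vartheta\|^2+f''|\langle\vartheta,\zeta\rangle|^2.
\]
Applying this to $f=\log R$ and using \eqref{kR}, we find
\[
g=\sum_k\bigl(\gamma_k+(m+x)s_k\bigr)L_k+p\,\|\vartheta\|^2+p'\,|\langle\vartheta,\zeta\rangle|^2.
\]
By Lemma~\ref{levi}, both forms are block diagonal, with one block of size $n_k$ for each $k$ and one
block in $\vartheta$. The last block of $g$ has the eigenvalue $p+tp'=x'$ in the direction of $\zeta$, and
the eigenvalue $p$ on the orthogonal complement. This gives $x'>0$ and \eqref{J}. Taking the trace,
\[
\Delta f=tf'\sum_k\frac{n_ks_k}{\gamma_k+(m+x)s_k}+(m-1)\frac{f'}{p}+\frac{f'+tf''}{x'}.
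\]
Since $f'/p=tf'/x$, this is \eqref{lap}.
\end{proof}

\subsection{The one-variable equation}

\begin{prop}\label{ode}
Each of the conditions {\rm(1)}, {\rm(2)}, {\rm(3)} of Theorem~\ref{main} holds if and only if $J$ is
constant.
\end{prop}

\begin{proof}
If $J$ is constant, then $\Ric(g)=-g$ by \eqref{ric}. The implications
(1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. It remains to show that (3) makes $J$ constant.

By \eqref{Rrat}, at $t=1$ the rational functions $p$ and $x$ have simple poles, $x'$ has a double pole,
and $x\to+\infty$ as $t\to1^-$. The numerator in \eqref{J} thus has a pole of order
$d+(m-1)+2=\ell$, and so does $R$. Hence $J$ is regular and nonzero at $t=1$, and $f=\log J$ is smooth
on $[0,1]$. Both $\mu'(x)/\mu(x)$ and $1/x'$ tend to $0$ as $t\to1^-$. By \eqref{lap} and \eqref{ric},
\begin{equation}\label{limS}
\lim_{t\to1^-}\Scal=-(n+m).
\end{equation}

Let $\mathcal E=\sum\zeta_j\,\de/\de\zeta_j$. This field is holomorphic and $\mathcal E\log K=x$, so
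$\mathcal E=\nabla^{1,0}x$. Therefore
\[
\nabla^{1,0}\Scal=\frac{\Scal'(t)}{x'(t)}\,\mathcal E.
\]
If this field is holomorphic, the real function $\Scal'/x'$ is holomorphic on the connected set
$D\setminus\Sigma$, hence constant. So $\Scal$ is an affine function of $x$. As $x$ is unbounded,
\eqref{limS} gives $\Scal\equiv-(n+m)$, that is, $\Delta f=0$. By \eqref{lap}, $\mu(x)\,tf'$ is constant.
It vanishes at $t=0$, and $\mu(x)>0$ for $t>0$. Hence $f'=0$.
\end{proof}

\subsection{Collapse of the radial factor}

\begin{thm}\label{coll}
The function $J$ is constant if and only if
\begin{equation}\label{two}
P(\xi)=\frac{(\xi+1)_d}{d!}\qquad\text{and}\qquad M(\xi)=\Bigl(1+\frac{\xi}{d+1}\Bigr)^d.
\end{equation}
In this case $R(t)=c\,(1-t)^{-\ell}$ for some $c>0$.
\end{thm}

\begin{proof}
We regard \eqref{J} as a rational function of $t\in\C$. Suppose that $R_0(\alpha)=0$. Then
$\alpha\ne0,1$, so $p$ and $x$ have simple poles at $\alpha$. The numerator in \eqref{J} has a pole of
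order $\ell$ at $\alpha$, while $R(\alpha)=0$. Thus $J$ has a pole at $\alpha$.

Consequently, if $J$ is constant, then $R_0$ has no complex zero and is a positive constant. By
\eqref{Rrat}, $R_0$ is constant if and only if $c_0=\dots=c_{d-1}=0$. Since $P(0)=1$, this is the first
identity in \eqref{two}.

Assume now that this first identity holds. Then
\[
p=\frac{\ell}{1-t},\qquad x'=\frac{\ell}{(1-t)^2},\qquad m+x+d+1=\frac{\ell}{1-t}.
\]
By \eqref{J}, $J$ is a positive multiple of $M(m+x)/(m+x+d+1)^d$. Since $M(0)=1$, it is constant if and
only if the second identity in \eqref{two} holds.
\end{proof}

\subsection{Determination of the parameter}

\begin{lem}\label{param}
The identities \eqref{two} are equivalent to condition {\rm(4)} of Theorem~\ref{main}.
\end{lem}

\begin{proof}
If $\s=0$, then $d=0$ and $P=M=1$, so \eqref{two} holds. Let $\s\ne0$, so that $d\ge1$, and assume
\eqref{two}. Comparing the roots of $M$, we get
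\begin{equation}\label{sk}
s_k=\frac{\gamma_k}{d+1}\qquad\text{whenever }s_k>0.
\end{equation}
Comparing the roots of $P$, we see that the numbers $(i+\frac{q_k}2)/s_k$, for $s_k>0$ and
$1\le i\le n_k$, are $1,2,\dots,d$. The smallest of them has $i=1$, so
\[
s_k=1+\frac{q_k}{2}
\]
for some index $k$. Together with \eqref{sk} and $\gamma_k=n_k+1+q_k$, this gives
\[
n_k=d+\frac{(d-1)\,q_k}{2}.
\]
But $n_k\le d$, with equality only if $s_k$ is the sole nonzero entry of $\s$. Therefore
\[
\s=\Bigl(1+\frac{q_k}2\Bigr)\e_k,\qquad n_k=d,\qquad (d-1)\,q_k=0.
\]
If $q_k=0$ we are in case (a). If $q_k>0$, then $n_k=1$, that is, $p_k=b_k=0$, and we are in case (b).

Conversely, in case (a) we have $d=n_k$ and $\gamma_k=d+1$, and \eqref{two} follows from \eqref{PM}. In
case (b) we have $d=1$ and $\gamma_k=2+q_k=2s_k$, so that $P(\xi)=1+\xi$ and $M(\xi)=1+\xi/2$.
\end{proof}

\subsection{The automorphism group}

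\begin{lem}\label{homog}
In case {\rm(a)}, the domain $D$ is a homogeneous Siegel domain.
\end{lem}

\begin{proof}
For $T\in\mathfrak n_{li}$, the vector $TE_k$ has weight $\tau_k^2\tau_l/\tau_i$, so it vanishes unless
$i=k$. As $q_k=0$, all the spaces $\mathfrak n_{lk}$ are zero. Hence $hE_k=\chi_k(h)E_k$ for every
$h\in H$.

For $\lambda<1$ the point $E-\lambda E_k$ lies in $A\cdot E\subset C$; in particular $E_k\in\overline C$.
The point $E-E_k$ is fixed by a one-parameter subgroup of $A$, so it is not in $C$. By convexity,
$E-\lambda E_k\in C$ exactly when $\lambda<1$. Applying $H$, we deduce that for $\lambda\ge0$ and $y\in V$,
\[
y-\lambda E_k\in C\quad\Longleftrightarrow\quad y\in C\ \text{ and }\ \lambda<\delta_k(y).
\]
Thus $D=\{\im z-Q(u,u)-\|\zeta\|^2E_k\in C\}$ is the Siegel domain of the Hermitian map
$Q(u,u')+\langle\zeta,\zeta'\rangle E_k$ on $U\times\C^m$. This map is $H$-equivariant if $H$ acts on $\zeta$
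by $\chi_k^{1/2}$. The corresponding maps \eqref{group} act transitively on $D$.
\end{proof}

Case (b) rests on the following criterion.

\begin{lem}\label{tangent}
Let $f>0$ and $\Psi$ be smooth real functions on a domain $B\subset\C^n$. Suppose that the Hartogs
domain $B_f=\{(Z,\zeta)\in B\times\C^m:\|\zeta\|^2<f(Z)\}$ has Bergman kernel
\[
K=c\,e^{\Psi}\,(f-\|\zeta\|^2)^{-\nu},\qquad c,\nu>0.
\]
Assume that
\begin{enumerate}[\rm(i)]
\item $\log f$ is not pluriharmonic on any nonempty open set;
\item no nonzero holomorphic vector field on $B$ takes all its values in the kernel of $\Lev\Psi$.
\end{enumerate}
Then every one-parameter group of automorphisms of $B_f$ preserves $B\times\{0\}$.
\end{lem}

\begin{proof}
Let $\Phi_\varepsilon$ be such a group, and let $X=(X',X'')$ be its holomorphic generator, split into base
and fiber components. Differentiating $(K\circ\Phi_\varepsilon)\,|\det\Phi_\varepsilon'|^2=K$ at
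$\varepsilon=0$ gives
\begin{equation}\label{kill}
\re\Bigl(\de\Psi(X')+\dv X-\nu\,\frac{\de f(X')-\langle X'',\zeta\rangle}{f-\|\zeta\|^2}\Bigr)=0.
\end{equation}
Fix a unit vector $\zeta_0\in\C^m$. On the discs $\zeta=\lambda\zeta_0$, $|\lambda|^2<f(Z)$, expand
\[
X'=\sum_{j\ge0}\xi_j\lambda^j,\qquad \langle X'',\zeta_0\rangle=\sum_{j\ge0}\alpha_j\lambda^j,\qquad
\dv X=\sum_{j\ge0}\beta_j\lambda^j.
\]
The $\xi_j$ are holomorphic vector fields on $B$, and $\alpha_j,\beta_j$ are holomorphic functions on
$B$. Note that $\langle X'',\zeta\rangle=\bar\lambda\sum\alpha_j\lambda^j$. As a function of $\arg\lambda$, the
expression in parentheses in \eqref{kill} has the following Fourier components of degrees $1$ and $-1$:
\[
\lambda\Bigl(\de\Psi(\xi_1)+\beta_1-\nu\,\frac{\de f(\xi_1)-\alpha_2|\lambda|^2}{f-|\lambda|^2}\Bigr),
\qquad \frac{\nu\,\alpha_0\,\bar\lambda}{f-|\lambda|^2}.
\]
By \eqref{kill}, the first is minus the conjugate of the second. This means that
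\[
\de\Psi(\xi_1)+\beta_1-\nu\alpha_2=\nu\,\frac{\de f(\xi_1)-\bar\alpha_0-\alpha_2f}{f-|\lambda|^2}.
\]
The left-hand side does not depend on $\lambda$, so both sides vanish.

In particular $\de\Psi(\xi_1)=\nu\alpha_2-\beta_1$ is holomorphic. Applying $\bar\de$, we see that $\xi_1$
takes its values in the kernel of $\Lev\Psi$. By (ii), $\xi_1=0$, and hence $\bar\alpha_0=-\alpha_2f$. Near
a point where $\alpha_0\ne0$ we would have $\log f=\log|\alpha_0|-\log|\alpha_2|$, contrary to (i). So
$\alpha_0=0$. As $\zeta_0$ was arbitrary, $X''(Z,0)=0$, and $X$ is tangent to $B\times\{0\}$.
\end{proof}

\begin{prop}\label{orbits}
In case {\rm(b)}, the orbits of $\Aut(D)$, and those of its identity component $\Aut_0(D)$, are the level
sets of $t$.
\end{prop}

\begin{proof}
Here $d=1$ and $\gamma_k\varphi_k=2\varphi$. By \eqref{kR} and Theorem~\ref{coll},
\[
K=c\,K_\W\,e^{m\varphi}(1-t)^{-(m+2)}=c'\,e^{\Psi}\,(e^{-\varphi}-\|\zeta\|^2)^{-(m+2)},
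\qquad \Psi=\sum_{l\ne k}\gamma_l\varphi_l.
\]
We verify the hypotheses of Lemma~\ref{tangent}. Condition (i) holds because $\Lev\varphi$ has rank one
at every point.

The form $\Lev\Psi$ is $G$-invariant, and by Lemma~\ref{levi} its kernel at $o$ is $W_k=\C E_k$. Hence its
kernel at $(z_0+ihE,0)$ is the line $\C\,hE_k$, for all $z_0\in V$ and $h\in H$. Suppose that a nonzero
holomorphic field $\xi$ takes its values in this kernel. After moving $\xi$ by an element of $G$, we may
assume that $\xi(o)\ne0$. Near $iE$, the map $z\mapsto[\xi(z,0)]\in\mathbb P(V_\C\times U)$ is holomorphic
and independent of $\re z$, so it is constant. Thus $hE_k\in\C E_k$ for $h$ near the identity, and
$TE_k\in\C E_k$ for all $T\in\mathfrak n$. However, $q_k>0$ provides $T\in\mathfrak n_{lk}$ with
$0\ne TE_k\in V_{lk}$. This contradiction proves (ii).

By Lemma~\ref{bounded} and H.~Cartan's theorem, $\Aut(D)$ is a Lie group. Its identity component is
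generated by one-parameter groups, so it preserves $\Sigma$ by Lemma~\ref{tangent}. It therefore
preserves the Bergman distance to $\Sigma$. By invariance under $G\times U(m)$, this distance is a function
$\psi(t)$. If $t_1<t_2$, every path from a point $P_2\in\{t=t_2\}$ to $\Sigma$ meets the closed set
$\{t=t_1\}$, so
\[
\psi(t_2)\ge\dist\bigl(P_2,\{t=t_1\}\bigr)+\psi(t_1)>\psi(t_1).
\]
Hence $\Aut_0(D)$ preserves $t$. It contains the connected group of automorphisms induced by
$G\times U(m)$, so its orbits are exactly the level sets of $t$.

Among these orbits, $\Sigma$ has real codimension $2m$ and all the others have real codimension one. An
arbitrary automorphism normalizes $\Aut_0(D)$ and thus permutes its orbits. So it preserves $\Sigma$, hence
$\psi(t)$, hence $t$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{ode}, each of (1), (2), (3) is equivalent to the constancy of $J$. By
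Theorem~\ref{coll} and Lemma~\ref{param}, so is (4).

If $\s=0$, then $D=\W\times\B^m$ is homogeneous. In case (a), $D$ is homogeneous by Lemma~\ref{homog}. In
case (b), Proposition~\ref{orbits} describes the orbits and shows that $D$ is not homogeneous. Finally, if
$D$ is homogeneous, the invariant function $J$ is constant, so (4) holds and (b) is excluded.
\end{proof}

\section{Proof of Theorem~\ref{counter}}\label{sec:B}

Write $y_1=\im z_1$, $v=\im w$ and $y_2=\im z_2$. The base of $D_{q,m}$ is the tube $\W$ over the Lorentz
cone
\[
C=\{Y=(y_1,v,y_2)\in\R\times\R^q\times\R:\ y_1>0,\ y_1y_2>\|v\|^2\}.
\]
In the notation of Section~\ref{sec:prel}, we have $r=2$, $U=0$ and $V_{21}=\R^q$. The group $H$ is
generated by the maps
\[
Y\mapsto(\tau_1^2y_1,\ \tau_1\tau_2v,\ \tau_2^2y_2),\qquad
Y\mapsto(y_1,\ v+y_1v_0,\ y_2+2v_0\cdot v+y_1\|v_0\|^2),\quad v_0\in\R^q.
\]
Thus $\delta_1=y_1$, $\delta_2=\rho_2$, $p_1=b_1=0$ and $q_1=q$. So $D_{q,m}=\W_{m,\sigma\e_1}$ belongs to
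case (b) of Theorem~\ref{main}. We now check the kernel and the Einstein equation without using
\eqref{gind} or Lemma~\ref{det}.

\subsection{The Bergman kernel}

Let $a\ge0$. By the Paley--Wiener theorem for tube domains (see, e.g., \cite{CP21}), the kernel of
$A^2(\W,y_1^a\,dV)$ on the diagonal is
\[
K_a=\frac{1}{(2\pi)^{q+2}}\int_{\{I_a<\infty\}}\frac{e^{-2\xi\cdot Y}}{I_a(\xi)}\,d\xi,
\qquad I_a(\xi)=\int_Ce^{-2\xi\cdot Y}y_1^a\,dY.
\]
Write $\xi=(\xi_1,\beta,\xi_2)$. Finiteness of $I_a$ requires $\xi_2>0$. Putting
$\kappa=\xi_1-\|\beta\|^2/(4\xi_2)$, we have
\[
\xi\cdot Y=\kappa y_1+\xi_2\rho_2+\frac{\xi_2}{y_1}\Bigl\|v+\frac{y_1}{2\xi_2}\beta\Bigr\|^2.
\]
Integrating successively in $\rho_2$, $v$ and $y_1$, we find that $I_a$ is finite exactly when
$\xi_2,\kappa>0$, and then
\[
I_a(\xi)=\frac{\pi^{q/2}\,\Gamma(a+\sigma)}{(2\xi_2)^{\sigma}(2\kappa)^{a+\sigma}}.
\]
In the integral for $K_a$ we use the variables $(\kappa,\beta,\xi_2)$. The Gaussian integral in $\beta$
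equals $(2\pi\xi_2/y_1)^{q/2}$, so
\begin{align*}
K_a&=\frac{y_1^{-q/2}}{(2\pi)^{q+2}\,\Gamma(a+\sigma)}
\int_0^\infty(2\kappa)^{a+\sigma}e^{-2\kappa y_1}d\kappa\int_0^\infty(2\xi_2)^{q+1}e^{-2\xi_2\rho_2}d\xi_2\\
&=\frac{(q+1)!}{4(2\pi)^{q+2}}\;\frac{a+\sigma}{y_1^{\,a+2\sigma}\rho_2^{\,q+2}}.
\end{align*}
We insert this in \eqref{FR} with $a=(j+m)\sigma$. Since $a+\sigma=\sigma(j+m+1)$, we obtain
\[
K=\frac{\sigma\,(q+1)!}{4(2\pi)^{q+2}\pi^m}\;\frac{1}{y_1^{(m+2)\sigma}\rho_2^{\,q+2}}
\sum_{j\ge0}(j+1)_{m+1}\Bigl(\frac{\|\zeta\|^2}{y_1^\sigma}\Bigr)^j.
\]
The sum equals $(m+1)!\,(y_1^\sigma/\rho_1)^{m+2}$, and \eqref{kex} follows.

\subsection{The Einstein identity}

Consider the $(1,0)$-forms
\[
\theta=dw-\frac{v}{y_1}\,dz_1,\qquad
\theta_0=dz_2-\frac{2\,v\cdot dw}{y_1}+\frac{\|v\|^2}{y_1^2}\,dz_1,\qquad
\vartheta=d\zeta-\frac{\sigma\zeta}{2iy_1}\,dz_1.
\]
The coframe $(dz_1,\theta,\theta_0,\vartheta)$ is obtained from $(dz_1,dw,dz_2,d\zeta)$ by a triangular matrix
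with unit diagonal. Direct differentiation gives
\begin{align}
\Lev(-\log\rho_1)&=\frac{\sigma y_1^{\sigma-2}}{4\rho_1}\,|dz_1|^2+\frac{\|\vartheta\|^2}{\rho_1}
+\frac{|\langle\vartheta,\zeta\rangle|^2}{\rho_1^2},\label{l1}\\
\Lev(-\log\rho_2)&=\frac{\|\theta\|^2}{2y_1\rho_2}+\frac{|\theta_0|^2}{4\rho_2^2}.\label{l2}
\end{align}
By \eqref{kex}, $g$ is $m+2$ times \eqref{l1} plus $q+2$ times \eqref{l2}. The first form involves only
$(dz_1,\vartheta)$ and the second only $(\theta,\theta_0)$. Using $1+\|\zeta\|^2/\rho_1=y_1^\sigma/\rho_1$, we get
\[
\det g=(m+2)^{m+1}\,\frac{\sigma\,y_1^{2\sigma-2}}{4\,\rho_1^{\,m+2}}\cdot
(q+2)^{q+1}\,\frac{1}{2^{q+2}\,y_1^{\,q}\,\rho_2^{\,q+2}}.
\]
Since $2\sigma-2=q$, the powers of $y_1$ cancel. Hence $\det g$ is a constant multiple of $K$, and
$\Ric(g)=-g$.

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
The kernel formula and the Einstein equation have just been proved. Contractibility, the bounded
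hyperconvex realization and completeness are given by Lemma~\ref{bounded}. Explicitly, a bounded
realization is obtained by applying the Cayley transform to the base and replacing $\zeta$ by
$(z_1+i)^{-\sigma}\zeta$.

The domain is not homogeneous by Proposition~\ref{orbits}. Here the hypotheses of Lemma~\ref{tangent} can
also be read off directly, with $f=y_1^\sigma$ and $\Psi=-(q+2)\log\rho_2$. Indeed, $\Lev\log y_1$ vanishes
nowhere. By \eqref{l2}, the kernel of $\Lev\Psi$ is spanned by $(1,\,v/y_1,\,\|v\|^2/y_1^2)$. No nonzero
multiple of this field is holomorphic, since $v/y_1$ is real and is not constant on any open set.

Finally, a biholomorphism $D_{q,m}\to D_{q',m'}$ maps orbits of the automorphism group to orbits. By
Proposition~\ref{orbits}, the largest real codimension of an orbit in $D_{q,m}$ is $2m$. Hence $m=m'$, and
then $q=q'$.
\end{proof}

\begin{thebibliography}{HCWZ26}

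\bibitem[BP98]{BP98}
Z.~B\l{}ocki and P.~Pflug, ``Hyperconvexity and Bergman completeness'', \emph{Nagoya Math. J.}, vol.~151,
pp.~221--225, 1998.

\bibitem[Cal79]{Cal79}
E.~Calabi, ``M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes'', \emph{Ann. Sci. \'Ecole Norm. Sup. (4)},
vol.~12, pp.~269--294, 1979.

\bibitem[CP21]{CP21}
M.~Calzi and M.~M. Peloso, ``Holomorphic function spaces on homogeneous Siegel domains'',
\emph{Dissertationes Math.}, vol.~563, 2021. arXiv:2009.11083.

\bibitem[DIL12]{DIL12}
A.~J. Di~Scala, H.~Ishi, and A.~Loi, ``K\"ahler immersions of homogeneous K\"ahler manifolds into complex
space forms'', \emph{Asian J. Math.}, vol.~16, 2012. arXiv:1009.4045.

\bibitem[Dor85]{Dor85}
J.~Dorfmeister, ``Simply transitive groups and K\"ahler structures on homogeneous Siegel domains'',
\emph{Trans. Amer. Math. Soc.}, vol.~288, pp.~293--305, 1985.

\bibitem[EG26]{EG26}
P.~Ebenfelt and S.~Ganguly, ``Rigidity of extremal and cscK Bergman metrics on pseudoconvex domains'',
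arXiv:2610.04590, 2026.

\bibitem[EXX24]{EXX24}
P.~Ebenfelt, M.~Xiao, and H.~Xu, ``K\"ahler--Einstein metrics and obstruction flatness II: Unit sphere
bundles'', \emph{J. Funct. Anal.}, vol.~286, Paper No.~110366, 2024.

\bibitem[FW97]{FW97}
S.~Fu and B.~Wong, ``On strictly pseudoconvex domains with K\"ahler--Einstein Bergman metrics'',
\emph{Math. Res. Lett.}, vol.~4, pp.~697--703, 1997.

\bibitem[Gin64]{Gin64}
S.~G. Gindikin, ``Analysis in homogeneous domains'', \emph{Russian Math. Surveys}, vol.~19, no.~4,
pp.~1--89, 1964.

\bibitem[HCWZ26]{HCWZ26}
Y.~Hao, M.~Chen, A.~Wang, and B.~Zhang, ``The curvature estimation of the complete K\"ahler--Einstein
metrics on the disk bundles'', arXiv:2609.14482, 2026.

\bibitem[HHL26]{HHL26}
C.-Y. Hsiao, X.~Huang, and X.~Li, ``Localization of Bergman kernels and the Cheng--Yau conjecture on real
analytic pseudoconvex domains'', arXiv:2604.05542, 2026.

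\bibitem[HX21]{HX21}
X.~Huang and M.~Xiao, ``Bergman--Einstein metrics, a generalization of Kerner's theorem and Stein spaces
with spherical boundaries'', \emph{J. Reine Angew. Math.}, vol.~770, pp.~183--203, 2021.

\bibitem[Ish]{Ish}
H.~Ishi, ``Harmonic analysis on Hartogs domains'' (in Japanese), symposium proceedings, pp.~139--150.
\url{https://www.math.sci.hokudai.ac.jp/coe/sympo/psrt/PSRT_36/15--p139-150.pdf}

\bibitem[IPY17]{IPY17}
H.~Ishi, J.-D. Park, and A.~Yamamori, ``Bergman kernel function for Hartogs domains over bounded
homogeneous domains'', \emph{J. Geom. Anal.}, vol.~27, pp.~1703--1736, 2017.

\bibitem[KO07]{KO07}
C.~Kai and T.~Ohsawa, ``A note on the Bergman metric of bounded homogeneous domains'', \emph{Nagoya Math.
J.}, vol.~186, pp.~157--163, 2007.

\bibitem[LL26]{LL26}
X.~Li and T.~Liu, ``CSC Bergman metrics are Einstein on pseudoconvex domains'', arXiv:2609.24853, 2026.

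\bibitem[Lig89]{Lig89}
E.~Ligocka, ``On the Forelli--Rudin construction and weighted Bergman projections'', \emph{Studia Math.},
vol.~94, pp.~257--272, 1989.

\bibitem[LMZ25]{LMZ25}
A.~Loi, R.~Mossa, and F.~Zuddas, ``On the Bergman metric of Cartan--Hartogs domains'', arXiv:2510.06405,
2025.

\bibitem[Mos26]{Mos26}
R.~Mossa, ``Bergman--Einstein rigidity for Hartogs domains over bounded homogeneous domains'',
arXiv:2604.15880, 2026.

\bibitem[NS06]{NS06}
S.~Y. Nemirovski and R.~G. Shafikov, ``Conjectures of Cheng and Ramadanov'', \emph{Uspekhi Mat. Nauk},
vol.~61, no.~4, pp.~193--194, 2006.

\bibitem[PS69]{PS69}
I.~I. Pyatetskii-Shapiro, \emph{Automorphic functions and the geometry of classical domains}, Gordon and
Breach, New York, 1969.

\bibitem[SX25]{SX25}
N.~Savale and M.~Xiao, ``K\"ahler--Einstein Bergman metrics on pseudoconvex domains of dimension two'',
\emph{Duke Math. J.}, vol.~174, 2025.

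\bibitem[Yau82]{Yau82}
S.~T. Yau, ``Problem section'', in \emph{Seminar on Differential Geometry}, Ann. of Math. Stud., no.~102,
Princeton Univ. Press, 1982, pp.~669--706.

\bibitem[Yua26]{Yua26}
Y.~Yuan, ``Yau's conjecture on smooth Reinhardt domains'', arXiv:2608.23089, 2026.

\end{thebibliography}

\end{document}
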